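\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{remark}[equation]{\indent \rm {\it Remark}}
\newenvironment{proof}{\par{\it Proof.}}{{\it Q.E.D.}\par\vskip3pt}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Lie}{\mathop{\mathrm{Lie}}}
\newcommand{\mult}{\mathop{\mathrm{mult}}\nolimits}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}

\title{Transversality of Curves and Divisors\\ in Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $D$ be a reduced divisor on a complex abelian variety $A$ having no
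factor defined over $\Qb$. It is proved that a morphism $f$ from a compact
curve of genus $g$ into $A$ satisfies $\deg f^*D\le\#f^{-1}(D)+cg$, apart
from explicitly described exceptions. The constant $c$ depends only on the
dimension of $A$ and the degrees of $A$ and $D$. This is an
$abc$-inequality with $\epsilon=0$. The proof uses a derivation of the
field of complex numbers. For arbitrary semi-abelian varieties a bound
independent of the degree of $f$ is deduced from the Zilber--Pink
conjecture, a proof of which has recently been announced. Applications are
given to subvarieties of codimension two and to ramified coverings.
\end{abstract}

\section{Introduction}

Extending work of Buium [Bu94], [Bu98], Noguchi and Winkelmann [NW04]
obtained the following bound, together with its analogue for semi-abelian
varieties.
\smallskip

\noindent{\bf Theorem A.}
{\it Let $D$ be an ample effective divisor with $D^n=d$ on an abelian
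variety $A$ of dimension $n$. If $f:C\to A$ is a morphism from a smooth
compact curve of genus $g$ and $f(C)\not\subset D$, then no multiplicity of
$f^*D$ exceeds a number $N(g,n,d)$.}
\smallskip

Theorem A gives $\deg f^*D\le N\cdot\#f^{-1}(D)$. The $abc$-Conjecture, in
the general form due to Vojta [Vo98], asks for a factor close to $1$ in
place of $N$. So the quantity to be estimated is the {\em excess}
\[
e(f,D)=\deg f^*D-\#f^{-1}(D)=\sum_{x\in f^{-1}(D)}(\mult_xf^*D-1).
\]
For entire curves the corresponding counting function is at most $\epsilon$
times the order function ([Ya04], [NWY08]). For rational points of abelian
varieties over function fields, Gao [Ga26] bounded the excess by $\epsilon$
times the height plus a constant, outside a proper closed subset. Proofs of
Vojta's general inequality, which also contains such an $\epsilon$-term,
have just been announced ([OA26a], [Pe26]). For the related problem of
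greatest common divisors there are estimates by a fractional power of the
degree in $(\C^*)^2$ ([CZ08]), and Dolce and Zucconi [DZ26] have bounds
polylogarithmic in the degree for curves of bounded genus in abelian
varieties. All these bounds grow with the degree of $f$.

The purpose of this article is to remove the degree altogether. For abelian
varieties without a factor defined over $\Qb$ we show:
\begin{enumerate}
\item Not only each multiplicity but the whole sum $e(f,D)$ is bounded in
terms of the numerical data.
\item The bound is linear in the genus, which is the best possible order.
\end{enumerate}

Some maps have to be excluded (Remark \ref{last}). Let $D$ be a reduced
divisor on a semi-abelian variety $A$ and let $B$ be a connected algebraic
subgroup. We say that $D$ is {\em reduced on} the coset $a+B$ if it does
not contain $a+B$ and cuts out a reduced, possibly zero, divisor on it. Let
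$\Delta(B)$ be the Zariski closure of the union of the cosets on which $D$
is not reduced. It is a proper closed subset of $A$, and $\Delta(0)=D$,
$\Delta(A)=\emptyset$. We say that a complex abelian variety {\em has no
arithmetic factor} if none of its non-zero abelian subvarieties can be
defined over $\Qb$.
\smallskip

\noindent{\bf Main Theorem.}
{\it For all $n,d\in\N$ there is a number $c=c(n,d)$ with the following
property. Let $A$ be an abelian variety of dimension $n$ with no arithmetic
factor, let $L$ be an ample line bundle on $A$, and let $D$ be a reduced
effective divisor with $L^n\le d$ and $D\cdot L^{n-1}\le d$. Let $C$ be a
smooth compact curve of genus $g$ and let $f:C\to A$ be a morphism. Then
either $f(C)\subset\Delta(B)$ for some abelian subvariety $B$, or
\[
\deg f^*D\le\#f^{-1}(D)+c\,g .
\]
If $A$ contains no elliptic curve, then only the finitely many $B$ with
$\deg_LB\le c$ are needed, so that the exceptional set is a proper closed
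subset of $A$.}
\smallskip

The hypothesis holds, for instance, for the powers of an elliptic curve
with transcendental $j$-invariant, and for all but countably many simple
abelian varieties. In the simple case the Main Theorem and its application
Theorem \ref{gcd} read as follows.

\begin{theorem}
Let $A$ be a simple abelian variety which cannot be defined over $\Qb$, let
$D$ be a reduced divisor, and let $Z$ be a reduced closed subvariety of
codimension at least two. There is a number $c$, depending only on $\dim A$
and on the degrees of $A,D,Z$ for some polarization, such that for every
morphism $f$ from a smooth compact curve $C$ of genus $g$ into $A$:
\begin{enumerate}
\item $f(C)\subset D$ or $e(f,D)\le cg$;
\item $f(C)\subset Z$ or $\deg f^*Z\le cg$.
\end{enumerate}
\end{theorem}

Taking for $Z$ a point, we see that a curve of geometric genus $g$ in such
an $A$ has multiplicity at most $cg$ everywhere, however large its degree.

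In the presence of an arithmetic factor the problem contains the
Manin--Mumford conjecture for curves over $\Qb$, and we do not obtain the
linear bound. We do obtain a bound depending only on the numerical data
from the Zilber--Pink conjecture for mixed Shimura varieties, stated as
(ZP) in \S6. A proof of that conjecture is announced in the preprint
[OA26b]. As we have not checked it, we list (ZP) as a hypothesis. It is
used for the next theorem only. A set of pairs $(A,D)$ is called a {\em
bounded family} if its members are fibers of one group scheme and one
closed subscheme, of finite type over a complex algebraic base. Fixing the
numerical data of [NW04] gives such a family.

\begin{theorem}\label{semi}
Assume {\rm(ZP)}. Fix $\gamma\in\N$ and a bounded family of pairs $(A,D)$,
where $A$ is a semi-abelian variety and $D$ a reduced divisor. Then there
is a number $N$ with the following property. Let $C$ be a smooth curve
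whose genus and number of punctures are at most $\gamma$, let $(A,D)$ be in
the family, and let $f:C\to A$ be a morphism. Then either
$f(C)\subset\Delta(B)$ for some connected algebraic subgroup $B$, or
$e(f,D)\le N$.
\end{theorem}

{\em Remark.}
Several ideas are taken from earlier work. That the differential of $f$ has
bounded complexity although $f$ has not is the starting point of [NW04].
Transcendental points were counted by means of a derivation of the ground
field by Hrushovski and Pillay [HP00], following Buium [Bu92]. Tangencies
with torsion multisections of elliptic surfaces were bounded in [CDMZ22]
and [UU21]. Multiple roots and singular intersections with subgroups were
treated as unlikely intersections in [ASZ17] and [BCO26]. Fiber powers were
used to extract uniformity from Pink's conjecture by Stoll [St19].

\section{Basic idea}

Suppose that $f$ is tangent to $D$ at far more than $g$ points. A tangency
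at $x$ means that $z=f(x)$ lies on $D$ and that $df(x)$ is tangent to $D$
at $z$. Since $df$ consists of holomorphic $1$-forms, these are equations
for $z$ whose coefficients are functions of degree $O(g)$ on $C$.

Differentiation along $C$ gives no further equation, because it lowers the
order of vanishing. We therefore bring in a derivation $\partial$ of the
field $\C$. One may think of it as moving all the data in a family, in
which each point of tangency traces out a curve. If two functions vanish on
this curve, so does their Jacobian determinant. After lifting $f$ to the
universal vector extension of $A$, its logarithmic derivative with respect
to $\partial$ has degree $O(g)$ as well. Thus the Jacobian determinant of
two of our equations is a new equation of the same kind.

By Noetherianity this process stops, at a variety $V$ along which
$\partial$ can be continued in such a way that $z-f(x)$ is horizontal. By a
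theorem of Buium the values of $z-f(x)$ then fill an abelian subvariety
$B$. So all the translates $f+b$, $b\in B$, are tangent to $D$, and by
generic smoothness this forces $D$ to be non-reduced on the cosets
$f(x)+B$.

The genus is unbounded, so there is no parameter space of finite type in
which to apply Noetherianity. We use instead the field of functions of
degree $O(g)$ attached to a sequence of counterexamples.

\section{Basic notions}

\subsection{Tangency along a subgroup}

Let $A$ be a semi-abelian variety and $D$ a reduced divisor. The general
fiber of $D\to A/B$ is reduced and of dimension less than $\dim B$, whence
$\Delta(B)\ne A$. If $A$ is abelian, the union of the cosets on which $D$
is not reduced is already closed. Indeed, $D\to A/B$ is proper, it is flat
over the open set where the fibers have dimension less than $\dim B$, and
reducedness of the fibers is then an open condition.

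For a morphism $f$ from a smooth curve $C$ to $A$ we consider the closed
set
\[
T_f=\{(x,y)\in C\times A:\ \mult_x(f+y)^*D\ge2\},
\]
where infinite multiplicity is allowed.

\begin{lemma}\label{tangent}
Assume $f(C)\not\subset D$. Let $B$ be a connected algebraic subgroup and
let $W\subset T_f\cap(C\times B)$ be an irreducible closed set which
dominates $C$ and meets $C\times\{0\}$. If $\dim W\ge\dim B$, then
$f(C)\subset\Delta(B)$.
\end{lemma}

\begin{proof}
Define $\sigma:C\times B\to A$ by $\sigma(x,y)=f(x)+y$. Then $\sigma^*D$ is
a divisor and $W$ is one of its components. Let $Y$ be the closure of the
image of $W$ in $B$; it contains $0$. If $Y\ne B$, then $W=C\times Y$ for
reasons of dimension, which gives $f(C)\subset D$. Hence $W\to B$ is
dominant, and so generically \'etale.

Let $\psi$ be a local equation of $W$ at a general point, $s$ a local
equation of $D$, and $t$ a local coordinate on $C$. Then
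$\partial\psi/\partial t\ne0$ on $W$. Write $\sigma^*s=\psi h$. Since
$W\subset T_f$, the function $\partial(\psi h)/\partial t$ vanishes on $W$,
and therefore so does $h$. Thus $2W\le\sigma^*D$. For all but finitely many
$x$ the fiber $\{x\}\times B$ meets $W$, and then $D$ is not reduced on
$f(x)+B$.
\end{proof}

\subsection{Logarithmic derivatives}\label{logder}

Adjoin to $\Q$ continuum many differential indeterminates and take the
differential closure. The resulting field is isomorphic to $\C$, and its
constants are $\Qb$. We thus fix a derivation $\partial$ of $\C$ such that
{\em $(\C,\partial)$ is differentially closed with field of constants
$\Qb$}.

Let $A$ be an abelian variety and let
\[
0\to E_0\to E\stackrel{p}{\to}A\to0
\]
be an extension by a vector group. A {\em $\partial$-structure} on $E$ is
an extension of $\partial$ to a derivation of the sheaf $\cO_E$, again
written $\partial$, which is compatible with the group law. Over any
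differential field of characteristic zero the universal vector extension
has such a structure (see [BP10], \S\S2--3, also for what follows).

Let $\Omega\supset\C$ be a field and $\theta$ a derivation of $\Omega$ with
$\theta|_\C=\kappa\partial$, where $\kappa=0$ or $1$. For
$\zeta\in E(\Omega)$ the map
$\varphi\mapsto\theta(\varphi(\zeta))-\kappa(\partial\varphi)(\zeta)$ is a
tangent vector at $\zeta$. So there is a unique invariant vector field
$\ell_\theta(\zeta)\in\Lie E\otimes\Omega$ such that
\begin{equation}\label{ell}
\theta(\varphi(\zeta))=\kappa(\partial\varphi)(\zeta)
+(\ell_\theta(\zeta)\varphi)(\zeta)
\end{equation}
for all local functions $\varphi$. The map $\ell_\theta$ is a group
homomorphism. For $w\in E_0\otimes\Omega$ we have
\begin{equation}\label{vector}
\ell_\theta(w)=\theta w+\kappa\mu(w)
\end{equation}
with a $\C$-linear map $\mu:E_0\to\Lie E$, because the difference
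$\ell_\theta(w)-\theta w$ is an additive polynomial in $w$. For $\kappa=0$
formula (\ref{ell}) defines the usual logarithmic derivative, on any
commutative algebraic group.

The differential algebraic form of the Mordell--Lang theorem (Buium [Bu92];
see also [Hr96], [PZ03]) says: {\it if $A$ has no arithmetic factor and
$\Gamma\subset A(\C)$ is a differential algebraic subgroup of finite
dimension, then every irreducible subvariety in which $\Gamma$ is Zariski
dense is a translate of an abelian subvariety.} We use it in the following
form.

\begin{theorem}\label{buium}
Assume that $A$ has no arithmetic factor. Let $\theta|_\C=\partial$ and let
$\zeta\in E(\Omega)$ satisfy $\ell_\theta(\zeta)=0$. Then the Zariski
closure $Y$ of $p(\zeta)$ over $\C$ is a translate of an abelian
subvariety.
\end{theorem}

Indeed, the image $\Gamma$ under $p$ of the kernel of $\ell_\partial$ in
$E(\C)$ has finite dimension. It meets every non-empty open subset of $Y$,
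since $(\C,\partial)$ is differentially closed.

\subsection{Derivations on a curve}\label{curve}

Let $k$ be the function field of a smooth compact curve $\bar C$ of genus
$g$. The degree of an element of $k$ is the number of its poles, counted
with multiplicity. Given a finite set $S\subset\bar C$, choose $t\in k$ of
degree $2g+1$ which is finite and unramified on $S$; a general pencil in a
very ample linear system will do. Put $\delta=d/dt$, and extend $\partial$
to $k$ by $\partial t=0$.

Let $u$ be a local parameter at $x\in\bar C$, and let $\partial_u$ be the
extension of $\partial$ with $\partial_uu=0$. Since $u$ is \'etale at $x$,
the derivation $\partial_u$ preserves $\cO_x$, and hence every power
$\m_x^j$, $j\in\mathbf Z$, of the maximal ideal. We have
\begin{equation}\label{compare}
\partial=\partial_u-(\partial_ut)\,\delta .
\end{equation}
Put $\nu_x=\max(0,\ord_xdt)$. Then $\sum_x\nu_x\le6g$, and $\nu_x=0$ on
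$S$. By (\ref{compare}) and $\ord_x\partial_ut\ge\ord_xt$, both $\delta$
and $\partial$ map $\cO_x$ into $\m_x^{-\nu_x}$ and $\m_x^j$ into
$\m_x^{j-1-\nu_x}$. In particular
\begin{equation}\label{degree}
\deg\delta\alpha,\ \deg\partial\alpha\ \le\ 2\deg\alpha+6g,
\qquad\alpha\in k.
\end{equation}

\begin{lemma}\label{lift}
Let $E$ carry a $\partial$-structure. Every morphism $f:\bar C\to A$ has a
lift $\tilde f\in E(k)$, regular on $S$, such that the coordinates of
$\ell_\partial(\tilde f)$ and $\ell_\delta(\tilde f)$ in any basis of
$\Lie E$ have degree at most $10g$.
\end{lemma}

\begin{proof}
Choose an effective divisor $P$ of degree $2g$ disjoint from $S$. On the
members of an affine covering $f$ has regular lifts $\zeta_j$. Their
differences form a cocycle with values in $E_0\otimes\cO$. Since
$H^1(\bar C,\cO(P))=0$, there are sections $w_j$ of $E_0\otimes\cO(P)$ such
that $\tilde f=\zeta_j+w_j$ is independent of $j$.

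Let $\theta$ be $\partial$ or $\delta$. Applying (\ref{ell}) to local
coordinates of $E$ at $\zeta_j(x)$, we see that $\ell_\theta(\zeta_j)$ has
a pole of order at most $\nu_x$ at $x$. By (\ref{vector}),
$\ell_\theta(w_j)$ has a pole of order at most $\nu_x+2\ord_xP$. The sum
over $x$ of the last number is at most $10g$.
\end{proof}

If $f$ is a morphism from an open part $C$ of $\bar C$ to a semi-abelian
variety, then invariant $1$-forms pull back to forms with at most simple
poles on $\bar C\setminus C$. Hence the coordinates of $\ell_\delta(f)$
have degree at most $6g+\#(\bar C\setminus C)$.

\subsection{Small functions}\label{small}

Fix a non-principal ultrafilter on $\N$. The words ``almost all $i$'' refer
to it. Let $K$ be the ultrapower of $\C$. It is an algebraically closed
field, and $\partial$ acts on it componentwise.

Let $C_i$ be smooth curves of genus $g_i$, with function fields $k_i$ and
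functions $t_i$ as in \S\ref{curve}. Put
$\gamma_i=g_i+\#(\bar C_i\setminus C_i)$ and assume $\gamma_i\ge1$. A
sequence $(w_i)$ of non-negative numbers is called {\em small} if there is
a real number $c$ with $w_i\le c\gamma_i$ for almost all $i$. Let $\kk$ be
the ultraproduct of the $k_i$ and set
\[
F=\{(\alpha_i)\in\kk:\ (\deg\alpha_i)\hbox{ is small}\}.
\]
This is a field with $K\subset F\subset\kk$. By (\ref{degree}) it is stable
under $\delta$ and $\partial$. The constants of $\delta$ in $\kk$ are $K$.

A variety, morphism or function over $K$ or $F$ is given by finitely many
coefficients. It therefore has {\em components} over $\C$ or $k_i$ for
almost all $i$, and any finite list of polynomial identities holds for
almost all components. Conversely, a sequence of fibers of a family of
finite type is the sequence of components of its fiber at a $K$-valued
point.

\section{The limit of a sequence of counterexamples}\label{limit}

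Throughout this section $(A_i,D_i)$ is a sequence in a bounded family, and
$f_i:C_i\to A_i$ are morphisms with
\begin{equation}\label{counter}
f_i(C_i)\not\subset D_i,\qquad \gamma_i\ge1,\qquad
e(f_i,D_i)/\gamma_i\to\infty .
\end{equation}
We choose $t_i$ for the set $S=f_i^{-1}(D_i)$. The $(A_i,D_i)$ are the
components of a pair $(A,D)$ over $K$. Two situations are treated at once.
\begin{enumerate}
\item[(I)] The $A_i$ are abelian and the $C_i$ compact. Then $p:E\to A$ is
the universal vector extension with its $\partial$-structure. Its
components $E_i$ are vector extensions with $\partial$-structure, and
$\tilde f_i$ is the lift given by Lemma \ref{lift}.
\item[(II)] The $A_i$ are semi-abelian. Then $E=A$, $p$ is the identity,
and $\tilde f_i=f_i$.
\end{enumerate}
In both cases we obtain points $f\in A(\kk)$ and $\tilde f\in E(\kk)$, and
$b=\ell_\delta(\tilde f)$ belongs to $\Lie E\otimes_KF$.

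Cover $A$ by finitely many affine open sets on which $D$ is principal. For
one of them, say $U^0$, the sum of $\mult_xf_i^*D_i-1$ over
\[
\Sigma_i=f_i^{-1}(D_i\cap U^0_i)
\]
is not small. Let $s$ be an equation of $D$ on $U^0$. The set
$U=p^{-1}(U^0)$ is affine, and we put
\[
R=\cO(U)\otimes_KF,\qquad \eta=1\otimes\delta+b .
\]
Then $R$ is a Noetherian ring and $\eta$ is a derivation of $R$. For
$\varphi\in R$ write $\hat\varphi=\varphi(\tilde f)\in\kk$. By (\ref{ell})
we have $\widehat{\eta\varphi}=\delta\hat\varphi$.

For a finite set $\Phi\subset R$ and $x\in\Sigma_i$ define
\[
m_x(\Phi)=\max\Bigl(0,\ \min_{\varphi\in\Phi}\ord_x\hat\varphi_i\Bigr),
\qquad w_i(\Phi)=\sum_{x\in\Sigma_i}m_x(\Phi).
\]
The poles of $\hat\varphi_i$ on $\Sigma_i$ come only from the coefficients
of $\varphi$ in $F$, so their total order is small. Consequently, if
$\Phi'$ lies in the ideal generated by $\Phi$, then
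\[
w_i(\Phi)\le w_i(\Phi')+\hbox{small}.
\]
We may therefore call an ideal {\em large} if $(w_i(\Phi))$ is not small
for one, hence for every, finite generating set $\Phi$. An ideal contained
in a large ideal is large, and the unit ideal is not large. By the choice
of $U^0$ the ideal $(s,\eta s)$ is large.

Let $I$ be maximal among the large ideals containing $(s,\eta s)$. Fix a
finite generating set $\Phi$ of $I$ which contains $s$ and $\eta s$, and
write $m_x=m_x(\Phi)$.

\begin{proposition}\label{ideal}
The ideal $I$ is prime, and the following hold.
\begin{enumerate}
\item[{\rm(i)}] Let $\psi\in R$. If for almost all $i$ we have
$\ord_x\hat\psi_i\ge m_x$ at every $x\in\Sigma_i$ with $m_x>0$, then
$\psi\in I$.
\item[{\rm(ii)}] There is $\varphi_0\in\Phi$ with
$\eta\varphi_0\notin I$.
\item[{\rm(iii)}] Let $\rho\in R\setminus I$ and finitely many elements of
$F$ be given. For almost all $i$ there is $x\in\Sigma_i$ with $m_x>0$ at
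which these elements are regular and $\hat\rho_i$ is regular and non-zero.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\psi\psi'\in I$, then $(I+R\psi)(I+R\psi')\subset I$ is large. The
weight $w_i$ of a product of two generating sets is at most the sum of
their weights. So one of the two factors is large, and equals $I$ by
maximality. Thus $I$ is prime.

(i) Adding $\psi$ to $\Phi$ does not change $w_i$.

(ii) Suppose that $\eta I\subset I$. Let $X\subset A_F$ be the closure of
the image under $p$ of the zero set of $I$. Then $X\subset D_F$, and the
ideal sheaf of $X$ is stable under $\delta+\ell_\delta(f)$. Translation by
$-f$ turns this derivation into $\delta$. A $\delta$-stable ideal is
defined over the constants, so
\[
X_\kk=f+(X_0)_\kk
\]
for a non-empty closed set $X_0\subset A$ defined over $K$. The closed set
\[
X'=\bigcap_{v\in X_0(K)}(X-v)
\]
is defined over $F$ and contains $f$. By (i), every function on $U^0_F$
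vanishing on $X'$ lies in $I$. Hence $X\subset X'$. For $v\in X_0(K)$ this
means $v+X_0\subset X_0$, and then $v+X_0=X_0$ by Noetherianity. As
$v\in X_0$, we get $0\in X_0$. So $f$ lies on $X\subset D_F$, contrary to
(\ref{counter}).

(iii) At $x\in\Sigma_i$ the derivation $\delta$ lowers every positive
finite order by exactly one. Hence
\[
\#\{x\in\Sigma_i:m_x>0\}=w_i(\Phi)-w_i(\Phi\cup\eta\Phi).
\]
The last term is small by (ii) and maximality, so the left side is not
small. The poles of the given elements and of the coefficients of $\rho$
form a set of small cardinality. The number of points with $m_x>0$ at which
$\hat\rho_i$ vanishes is at most $w_i(\Phi\cup\{\rho\})$, which is small
too.
\end{proof}

The $i$-th component of an element of $R$ is a rational function on
$C_i\times U_i$. We now return from the limit to these varieties.

\begin{lemma}\label{germ}
Let finitely many elements of $R$ be given. For almost all $i$ there is a
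point $q=(x,\tilde f_i(x))$, $x\in\Sigma_i$, with the following properties.
\begin{enumerate}
\item[{\rm(i)}] The given elements and those of $\Phi$ are regular at $q$,
and $\eta\varphi_0$ is a unit at $q$.
\item[{\rm(ii)}] Near $q$ the equations $\Phi$ define, as a scheme, an
irreducible subvariety $V\subset C_i\times U_i$ which passes through $q$
and is smooth over $C_i$ there, of relative dimension $\dim R/I$.
\item[{\rm(iii)}] The closure $W\subset C_i\times A_i$ of the image of $V$
under $(x',\zeta)\mapsto(x',p(\zeta)-f_i(x'))$ is contained in $T_{f_i}$,
dominates $C_i$ and meets $C_i\times\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=\dim E-\dim R/I$ and let $(v_j)$ be a basis of $\Lie E$. The
variety defined by $I$ is generically smooth over $F$. So there are
$\psi_1,\ldots,\psi_h\in I$ and $\rho_1\notin I$ with
$\rho_1I\subset(\psi_1,\ldots,\psi_h)$, and an $h\times h$ minor $\rho_2$
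of $(v_j\psi_l)$ which is not in $I$. Apply Proposition \ref{ideal} (iii)
to $\rho=\rho_1\rho_2\,\eta\varphi_0$ and to all coefficients occurring in
the given elements, in the elements just named, and in the identities
expressing the inclusions
$\rho_1I\subset(\psi_1,\ldots,\psi_h)\subset(\Phi)$. This gives (i), and
(ii) follows from the Jacobian criterion.

The functions $s$ and $\eta s$ vanish on $V$. The value of $\eta s$ at a
general point $(x',\zeta)$ is the derivative of $s$ at $p(\zeta)$ in the
direction $(df_i/dt_i)(x')$. Hence $W\subset T_{f_i}$. Finally $V$
dominates $C_i$, and $q$ is mapped to $(x,0)$.
\end{proof}

In view of Lemma \ref{tangent}, it remains to find a connected subgroup $B$
with $W\subset C_i\times B$ and $\dim B\le\dim W$.

\section{Proof of the Main Theorem}

Since $L^3$ is very ample, the pairs $(A,D)$ with given $n$ and $d$ form a
bounded family. If $g=0$, then $f$ is constant and there is nothing to
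prove. So if the first assertion fails, there is a sequence as in
(\ref{counter}) such that no $A_i$ has an arithmetic factor and
$f_i(C_i)\not\subset\Delta(B)$ for all $i$ and $B$. We apply \S\ref{limit}
in situation (I).

By Lemma \ref{lift}, $a=\ell_\partial(\tilde f)$ belongs to
$\Lie E\otimes_KF$. The derivations $\partial$ of $\cO(U)$ and of $F$ agree
on $K$, so they define a derivation $\partial$ of $R$. Put
$\xi=\partial+a$. Then (\ref{ell}) gives
$\widehat{\xi\varphi}=\partial\hat\varphi$. The following is the key step.

\begin{lemma}\label{key}
For $\varphi,\psi\in\Phi$ the determinant
$[\varphi,\psi]=\xi\varphi\cdot\eta\psi-\xi\psi\cdot\eta\varphi$ lies in
$I$.
\end{lemma}

\begin{proof}
Let $x\in\Sigma_i$ with $m=m_x>0$, and put $u=t_i-t_i(x)$. By
(\ref{compare}), the value of $[\varphi,\psi]$ at $\tilde f_i$ is
\[
\partial\hat\varphi_i\cdot\delta\hat\psi_i
-\partial\hat\psi_i\cdot\delta\hat\varphi_i
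=\partial_u\hat\varphi_i\cdot\delta\hat\psi_i
-\partial_u\hat\psi_i\cdot\delta\hat\varphi_i .
\]
Since $\partial_u$ preserves $\m_x^m$, this has order at least $2m-1\ge m$
at $x$. Now use Proposition \ref{ideal} (i).
\end{proof}

For each $\varphi\in\Phi$ write $[\varphi,\varphi_0]$ as an $R$-linear
combination of $\Phi$. Apply Lemma \ref{germ} to the coefficients of these
combinations. For almost all $i$ we get $q$, $V$ and $W$. Let $\cO_q$ be
the local ring of $C_i\times U_i$ at $q$. The derivations $\partial$ and
$\delta$ preserve $\cO_x$, and $a_i,b_i$ are regular at $x$. Hence $\xi$
and $\eta$ act on $\cO_q$. Put
\[
\tau=-\frac{\xi\varphi_0}{\eta\varphi_0}\in\cO_q,\qquad
\theta=\xi+\tau\eta .
\]
For $\varphi\in\Phi$ we have
$\theta\varphi=[\varphi,\varphi_0]/\eta\varphi_0$, which lies in the ideal
of $V$. So $\theta$ induces a derivation of the function field
$\Omega=\C(V)$. Its restriction to $k_i\subset\Omega$ is
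$\partial+\tau\delta$; in particular $\theta|_\C=\partial$.

We have two points of $E_i(\Omega)$: the projection $\zeta:V\to E_i$, and
$\tilde f_i$. For $\varphi\in\cO(U_i)$,
\begin{align*}
\theta(\varphi(\zeta))&=(\xi\varphi+\tau\eta\varphi)(\zeta)
=(\partial\varphi)(\zeta)+((a_i+\tau b_i)\varphi)(\zeta),\\
\theta(\varphi(\tilde f_i))&=(\partial+\tau\delta)(\varphi(\tilde f_i))
=(\partial\varphi)(\tilde f_i)+((a_i+\tau b_i)\varphi)(\tilde f_i).
\end{align*}
Thus both points have logarithmic derivative $a_i+\tau b_i$, and
\[
\ell_\theta(\zeta-\tilde f_i)=0 .
\]
By Theorem \ref{buium}, the closure $B_i$ of the image of $W$ in $A_i$ is a
translate of an abelian subvariety. It contains $0$, so it is an abelian
subvariety. Clearly $\dim W\ge\dim B_i$. Lemma \ref{tangent} yields
$f_i(C_i)\subset\Delta(B_i)$, a contradiction.

For the last assertion we run the same argument on a sequence in which the
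$A_i$ contain no elliptic curve, assuming $f_i(C_i)\not\subset\Delta(B)$
only for $\deg B\le i$. It suffices to show that $\deg B_i$ is bounded for
almost all $i$. Let $Y_i$ be a component of a general fiber of $W\to C_i$.
Then $Y_i\subset B_i$ and $\dim Y_i\ge\dim B_i-1$. Up to translation, $Y_i$
is the closure of the image under $p$ of a component of the subset of $U_i$
cut out by $\Phi$ over a point of $C_i$. The equations $\Phi$, the variety
$U_i$ and the map $p$ have degrees independent of $i$, so $\deg Y_i$ is
bounded by B\'ezout's theorem. The abelian subvariety $B_i'$ generated by
$Y_i-Y_i$ is the sum of $n$ copies of $Y_i-Y_i$, and has bounded degree as
well. Now $\dim B_i/B_i'\le1$ and $A_i$ contains no elliptic curve. By
Poincar\'e reducibility $B_i=B_i'$. {\it Q.E.D.}

\section{The semi-abelian case}

\subsection{Unlikely intersections}

For an irreducible subvariety $X$ of a connected mixed Shimura variety, let
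$\langle X\rangle$ be the smallest special subvariety containing it. We use
the Zilber--Pink conjecture in the form given by Pink [Pi05]:
\smallskip

\noindent(ZP) {\it If $X$ is defined over $\Qb$, then the points
$P\in X(\C)$ with $\dim\langle P\rangle<\dim\langle X\rangle-\dim X$ are
not Zariski dense in $X$.}
\smallskip

The closure of these points is defined over $\Qb$, since special
subvarieties are.

Semi-abelian varieties $G$ of given dimension and toric rank, with a
principal polarization of the abelian quotient, a basis of the characters
of the torus and a level structure, are parametrized by a mixed Shimura
variety $M_0$. The $l$-th fiber power $M_l\to M_0$ of the universal family
is again a mixed Shimura variety ([Pi05]). We need two standard facts.
\begin{enumerate}
\item[(a)] A special subvariety of $M_l$ meets a fiber $G^l$ in a finite
union of cosets of algebraic subgroups.
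\item[(b)] If $H\subset G$ is an algebraic subgroup and $P\in H^l$, then
$\dim\langle P\rangle\le\dim M_0+l\dim H$.
\end{enumerate}
Indeed, the fibers of a special subvariety over $M_0$ are unions of orbits
corresponding to a mixed Hodge substructure of $H_1(G^l,\Q)$. For
$\langle P\rangle$ this substructure is the kernel of the map from the
Mumford--Tate group of the $1$-motive $[\mathbf Z^l\to G]$ to that of $G$,
and it lies in $H_1(H^0,\Q)^l$.

\begin{lemma}\label{zp}
Assume {\rm(ZP)}. Let $G$ be a semi-abelian variety over $K$, and let
$Y\subset G$ be an irreducible subvariety which contains $0$ and generates
$G$. Let $H_i\subset G_i$ be algebraic subgroups. Suppose that the points
$y\in Y(K)$ with $y_i\in H_i$ for almost all $i$ are Zariski dense in $Y$.
Then $\dim G_i/H_i\le\dim Y$ for almost all $i$.
\end{lemma}

\begin{proof}
After an isogeny, $G$ is the fiber at a $K$-valued point of $M_0$. This
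point and $Y$ are defined over a field of finite transcendence degree $h$
over $\Qb$. Put $r=\dim Y$ and fix $l>h+\dim M_0$. The Zariski closure $X$
of $Y^l$ in $M_l$ over $\Qb$ is irreducible, and $\dim X\le h+lr$. The set
$Y^l$ lies in no proper coset of $G^l$. Since $K$ and $\C$ are isomorphic
over $\Qb$, fact (a) applies and gives $\dim\langle X\rangle\ge l\dim G$.

Suppose that $\dim G_i/H_i\ge r+1$ for almost all $i$. If $P\in Y^l(K)$
satisfies $P_i\in H_i^l$ for almost all $i$, then by (b)
\[
\dim\langle P_i\rangle\le\dim M_0+l(\dim G-r-1)
<\dim\langle X\rangle-\dim X .
\]
By (ZP), almost all $P_i$, and hence $P$, lie in one proper closed subset
of $X$ defined over $\Qb$. This is impossible, because such points $P$ are
dense in $Y^l$.
\end{proof}

\subsection{Proof of Theorem \ref{semi}}

If the theorem fails, there is a sequence as in (\ref{counter}) with fixed
genus and number of punctures, such that $f_i(C_i)\not\subset\Delta(B)$ for
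all $i$ and $B$. We apply \S\ref{limit} in situation (II).

The $\bar C_i$ have projective embeddings of degree $2g+1$, so the $C_i$
are the components of a curve $C$ over $K$. A function of bounded degree is
a quotient of forms of bounded degree, whence $F=K(C)$. The closure
$\mathcal V\subset C\times A$ of the zero set of $I$ is thus an irreducible
$K$-variety of dimension $r=\dim R/I+1$. Away from finitely many points of
$C$ it is defined in $C\times U$ by $\Phi$. Hence Proposition \ref{ideal}
(iii) shows that the points of the form $(x_i,f_i(x_i))_i$ are Zariski
dense in $\mathcal V$. Let $P_0$ be one of them.

Let $\alpha:C\to J$ be the quasi-Albanese map. Its construction works in
families, so its components are the quasi-Albanese maps of the $C_i$. We
can write $f_i=\lambda_i\circ\alpha_i+\hbox{const}$ with homomorphisms
$\lambda_i:J_i\to A_i$. Let $Y\subset J\times A$ be the closure of the
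image of $\mathcal V$, translated so that $P_0$ goes to $0$. Let $G$ be the
subgroup generated by $Y$. Denote by $H_i$ and $B_i$ the kernel and the
image of
\[
G_i\to A_i,\qquad(u,z)\mapsto z-\lambda_i(u).
\]
The dense set of points just found is sent to points with components in
$H_i$. So $\dim B_i\le r$ for almost all $i$, by Lemma \ref{zp}.

Take $V$ and $W$ from Lemma \ref{germ}. Then $V\subset\mathcal V_i$, so
$z-f_i(x)\in B_i$ for all $(x,z)\in V$. Thus $W\subset C_i\times B_i$ and
$\dim W=\dim V=r\ge\dim B_i$. Lemma \ref{tangent} gives
$f_i(C_i)\subset\Delta(B_i)$, a contradiction. {\it Q.E.D.}

\section{Applications}

We begin with a bound for greatest common divisors.

\begin{theorem}\label{gcd}
Let $A,L,C,f$ be as in the Main Theorem, and let $Z\subset A$ be a reduced
closed subvariety whose components have total degree at most $d$. Assume
that for every abelian subvariety $B$ and general $x\in C$ the set
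$Z\cap(f(x)+B)$ is empty or of codimension at least two in $f(x)+B$. Then
\[
\deg f^*Z\le c'(n,d)\,g .
\]
\end{theorem}

\begin{proof}
The triples $(A,L,Z)$ are bounded, so there is $m=m(n,d)$ such that
$\mathcal I_Z\otimes L^m$ is generated by its global sections. As there are
only countably many $B$, the assumption holds for all of them at one point
$x_0$. Let $D_1,D_2$ be the divisors of two very general sections, and put
$D=D_1+D_2$. On each coset $f(x_0)+B$ the base locus has codimension at
least two or is empty. By Bertini's theorem $D$ is reduced on all these
cosets, including $A$ itself. Hence $f(x_0)\notin\Delta(B)$ for all $B$,
and the Main Theorem applies to $D$. Since
$\mult_xf^*D\ge2\mult_xf^*Z$, we have $\deg f^*Z\le e(f,D)$.
\end{proof}

Next we obtain Vojta's inequality with $\epsilon=0$ for ramified coverings
and blow-ups of $A$. We make no claim about the best coefficient of the
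genus.

\begin{theorem}
Let $A$ be an abelian variety with no arithmetic factor, let $\pi:X\to A$
be a surjective generically finite morphism from a smooth projective
variety, and let $H$ be a reduced effective divisor on $X$. There are a
number $c$ and a countable union $Z$ of proper closed subsets of $X$ such
that
\[
\deg f^*(K_X+H)\le\#f^{-1}(H)+c\,g
\]
for every morphism $f$ from a smooth compact curve $C$ of genus $g$ into
$X$ with $f(C)\not\subset Z$. If $A$ contains no elliptic curve, $Z$ may be
taken closed.
\end{theorem}

\begin{proof}
The class $K_X$ is represented by the ramification divisor $R_\pi$. Choose
a reduced divisor $D$ on $A$ which contains the images of $R_\pi$ and $H$,
and which is singular along the images of the contracted components of
$R_\pi$. Then $\pi^*D$ has multiplicity at least two at every point of
$R_\pi$. Moreover $H\le\pi^*D$, and $R_\pi+H\le m\,\pi^*D$ for some $m$.
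Let $Z$ be the inverse image of the exceptional set of the Main Theorem.

Put $\mu_x=\mult_x(\pi\circ f)^*D$. If $\mu_x\le1$, then
$f(x)\notin R_\pi$ and $\mult_xf^*H\le1$. If $\mu_x\ge2$, then
$\mult_xf^*(R_\pi+H)\le m\mu_x\le2m(\mu_x-1)$. Summing over $x$ we get
\[
\deg f^*(K_X+H)\le\#f^{-1}(H)+2m\,e(\pi\circ f,D),
\]
and the Main Theorem finishes the proof.
\end{proof}

\begin{remark}\label{last}{\rm
\begin{enumerate}
\item The exceptions cannot be omitted, and in general they do not lie in a
proper closed subset. Let $A=C\times C$ with $C$ an elliptic curve, and let
$D=C\times\{0\}+\{0\}\times C$. For coprime positive integers $a,b$ the map
$f(x)=(max,mbx)$ has $g=1$ and $e(f,D)=m^2$. Its image is an elliptic curve
$B$ contained in $\Delta(B)$, and these curves are dense in $A$.
\item Composing $f$ with an unramified covering of degree $m$ multiplies
both $e(f,D)$ and $g-1$ by $m$. So the linear order in $g$ is sharp.
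\item Let $\iota$ embed a curve $C$ of genus at least two into its
Jacobian. For $f=m\iota$ and $Z=\{0\}$, the number $\deg f^*Z$ is the
number of $m$-torsion points on $C$. Thus Theorem \ref{gcd} without the
hypothesis on $A$ would contain the uniform Manin--Mumford theorem, with a
bound linear in $g$ for curves mapping to an abelian variety of fixed
dimension and degree. We expect that the Main Theorem holds without this
hypothesis, but have not proved it.
\end{enumerate}}
\end{remark}

\end{document}
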